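\documentclass[12pt,oneside]{amsart}
\usepackage[T1]{fontenc}
\usepackage[letterpaper]{geometry}
\usepackage{amssymb,amsthm}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{extthm}{Theorem}
\renewcommand{\theextthm}{\Alph{extthm}}
\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem*{defn*}{Definition}
\theoremstyle{remark}
\newtheorem*{rem*}{Remark}

\newcommand{\bbZ}{\mathbb{Z}}
\newcommand{\bbC}{\mathbb{C}}
\newcommand{\bbX}{\mathbb{X}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\fC}{\mathfrak{C}}
\newcommand{\betti}{\beta_1^{(2)}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\begin{document}

\title{Lebesgue spectrum and mixing of non-singular Bernoulli actions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every non-singular Bernoulli shift, over any state space, either has countable Lebesgue spectrum or admits an absolutely continuous stationary product probability. The same dichotomy holds for the Bernoulli actions of a countably infinite group if and only if its first $\ell^2$-Betti number vanishes, and in particular for all amenable groups. We also show that a non-atomic Bernoulli action of an amenable group on two symbols is either dissipative or weakly mixing.
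\end{abstract}

\maketitle

\subsection*{Introduction}

The subject of this article is the Koopman representation of a non-singular Bernoulli action, that is, of the shift action of a countably infinite group $G$ on $S^G$ with a quasi-invariant product measure.

Kosloff \cite{Ko1} proved that a non-singular Bernoulli shift on $\{0,1\}^{\bbZ}$ which has no equivalent stationary product probability is of zero type: its maximal spectral type is a Rajchman measure. (Atomic measures have to be excluded; see the remark after Corollary \ref{cor:Z}.) Through Kakutani's theorem, zero type is a question about the growth of a cocycle with values in $\ell^2(G)$. Peterson and Thom \cite{PT} showed that on an amenable group such a cocycle is either bounded or proper, and this carries the zero-type dichotomy to amenable groups. Vaes and Wahl \cite[Theorem 3.1]{VW} showed that if $H^1(G,\ell^2(G))=0$, then an absolutely continuous stationary product probability always exists.

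These results do not determine the spectrum, since a Rajchman measure can be singular. The spectrum is Lebesgue for stationary shifts and for dissipative ones, and the usual argument for $K$-automorphisms applies when the marginals are constant on a half line. We know of no earlier result covering general shifts. Estimates of correlations alone will not give one, because the cocycle can grow arbitrarily slowly \cite{VW}.

In the first section we determine the Koopman representation up to unitary equivalence, for every state space and every group whose first $\ell^2$-Betti number $\betti(G)$ vanishes. It is the countable multiple of the regular representation, plus one invariant vector when there is an absolutely continuous stationary product probability. Thus the weakly mixing Bernoulli shifts of types ${\rm II}_\infty$ and ${\rm III}_\lambda$, $0\le\lambda\le1$ (see \cite{BV1}), all have countable Lebesgue spectrum.

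The proof shows that a vector which changes sign when two coordinates are exchanged generates a subrepresentation of the regular representation. Exchanging coordinates is a known way of proving ergodicity of these actions \cite{Ko2,Da,BKV}. It requires a comparison of the marginals at $ga$ and $gb$, whereas non-singularity compares those at $ag$ and $bg$. For abelian groups there is no difference. However, Avraham-Re'em and Kosloff \cite{AK} showed that on every amenable group with an infinite conjugacy class the right shift can be singular while the left shift is non-singular and weakly mixing. We get around this with a Poincar\'e inequality which holds on every finite subset of $G$ with the same constant.

The second section applies this inequality to ergodicity. We prove that a non-atomic Bernoulli action of an amenable group on $\{0,1\}^G$ is dissipative or weakly mixing. This was known when the marginals stay away from $0$ and $1$ \cite{Ko2,Da}, and when the right shift is also non-singular \cite[Theorem 3.2]{BKV}. For $G=\bbZ$ and general state spaces see \cite{BV2}.

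In the last section we show that the spectral dichotomy fails for every group with $\betti(G)>0$, so that it characterises the vanishing of $\betti(G)$.

\subsection*{Preliminaries}

Throughout, $G$ is a countably infinite group with identity $e$. Let $(T_g)_{g\in G}$ be a non-singular action on a standard probability space $(X,P)$ and write $T_g'=dP\circ T_g/dP$. The \emph{Koopman representation} on $L^2(P)$ is
\[
U_gf=\sqrt{T_{g^{-1}}'}\cdot f\circ T_{g^{-1}}.
\]
Its invariant vectors $f$ of norm one give invariant probabilities $|f|^2P$. Conversely, an invariant probability $m\ll P$ gives the invariant vector $\sqrt{dm/dP}$.

Let $\lambda$ be the left regular representation, $(\lambda_gy)(h)=y(g^{-1}h)$, and let $\lambda^\infty$ be the direct sum of countably infinitely many copies of it. For $G=\bbZ$, the relation $U\cong\lambda^\infty$ means countable Lebesgue spectrum. We use two standard facts about unitary representations. The partial isometry in the polar decomposition of a closed densely defined intertwiner is an intertwiner. Two representations, each of which embeds in the other, are equivalent.

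\begin{defn*}
Let $\fC=\{x:\sum_gT_g'(x)=\infty\}$. The action is \emph{conservative} if $P(\fC)=1$ and \emph{dissipative} if $P(\fC)=0$. It is \emph{weakly mixing} if its product with every ergodic probability preserving action is ergodic. It is of \emph{zero type} if all matrix coefficients of $U$ tend to $0$ at infinity.
\end{defn*}

For a function $z$ from $G$ to a Hilbert space put
\[
d_z(g)=\sum_{h\in G}\|z(gh)-z(h)\|^2 .
\]
Then $d_z(g^{-1})=d_z(g)$ and $\sqrt{d_z}$ is subadditive, so $d_z(gh)\le2d_z(g)+2d_z(h)$. Let $\mathcal D(G)$ be the space of $z:G\to\bbC$ with $d_z(g)<\infty$ for all $g$. The cocycles $G\to\ell^2(G)$ are exactly the maps $g\mapsto\lambda_gz-z$ with $z\in\mathcal D(G)$. Such a cocycle is inner when $z\in\ell^2(G)+\bbC$, which happens if and only if $d_z$ is bounded.

Infinite amenable groups have $\betti(G)=0$ by \cite{CG}. The only other facts about $\betti$ that we need are the following, from \cite[Theorem 2.2, Corollary 2.4 and its proof, Theorem 2.6]{PT}.

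\begin{extthm}\label{ext:PT}
(a) If $\betti(G)=0$ and $z\in\mathcal D(G)$, there are $y_n\in\ell^2(G)$ with $\lambda_gy_n-y_n\to\lambda_gz-z$ in $\ell^2(G)$ for every $g\in G$.

(b) If $\betti(G)>0$, there is $z\in\mathcal D(G)$ with $d_z$ unbounded. If moreover $G$ has an infinite amenable subgroup, $z$ can be chosen so that $d_z$ is also bounded on some infinite set.
\end{extthm}

\subsection*{The Hellinger integral and product vectors}

Let $S$ be a standard Borel space, $\bbX=S^G$ and $(T_gx)_h=x_{g^{-1}h}$. Let $P=\prod_{h\in G}P_h$ be a product probability for which this action is non-singular. The marginals are then mutually equivalent. Fix a $\sigma$-finite measure $\nu$ in their class and put
\[
\cH=L^2(S,\nu),\qquad \xi_h=\sqrt{dP_h/d\nu},\qquad d(g)=\sum_{h\in G}\|\xi_{gh}-\xi_h\|^2.
\]
We always assume that $P$ is not a point mass, so $\dim\cH\ge2$. By Kakutani's theorem \cite{Kak}, for equivalent marginals non-singularity amounts to $d(g)<\infty$ for all $g$. In that case
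\[
\sqrt{T_g'(x)}=\prod_{h\in G}\frac{\xi_{gh}(x_h)}{\xi_h(x_h)},
\]
with convergence almost everywhere and in $L^2(P)$.

The \emph{Hellinger integral} of two probabilities with densities $p,q$ is $\rho=\int\sqrt{pq}$. Here $\rho(P,P\circ T_g)=\ip{U_g1}{1}=\prod_h\ip{\xi_{gh}}{\xi_h}$. For non-negative unit vectors we have $\ip{p}{q}=1-\frac12\|p-q\|^2\in[0,1]$. Hence for every finite $F\subset G$,
\begin{equation}\label{eq:hell}
\prod_{h\notin F}\ip{\xi_{g^{-1}h}}{\xi_h}\le e^{|F|}\,e^{-d(g)/2}.\tag{H}
\end{equation}

A family $\eta=(\eta_h)_{h\in G}$ of unit vectors in $\cH$ is \emph{local} if $\eta_h=\xi_h$ for all but finitely many $h$. The functions
\[
[\eta](x)=\prod_{h\in G}\frac{\eta_h(x_h)}{\xi_h(x_h)},\qquad\eta\text{ local},
\]
span a dense subspace of $L^2(P)$. More generally, suppose that $\eta_h\ge0$ for all but finitely many $h$ and that $\sum_h\|\eta_h-\xi_h\|^2<\infty$. The tails of $\prod_h\ip{\eta_h}{\xi_h}$ then tend to $1$, so the partial products defining $[\eta]$ converge in $L^2(P)$. For such families,
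\[
\ip{[\eta]}{[\zeta]}=\prod_{h\in G}\ip{\eta_h}{\zeta_h},\qquad U_g[\eta]=\big[(\eta_{g^{-1}h})_{h\in G}\big].
\]
The second identity follows from the formula for $T_g'$ when $\eta$ is local, and by approximation in general.

For $a\ne b$ in $G$, let $\sigma_{ab}$ be the non-singular map of $\bbX$ which exchanges $x_a$ and $x_b$, and let $V_{ab}$ be its Koopman operator. It is a self-adjoint unitary, and it acts on $[\eta]$ by exchanging $\eta_a$ and $\eta_b$.

\section{Bernoulli actions have Lebesgue spectrum}

In this section we assume that $\betti(G)=0$.

\begin{thm}\label{thm:main}
Let $P$ be a non-singular product measure on $S^G$ which is not a point mass. Then exactly one of the following holds.
\begin{enumerate}
\item[(i)] There is a probability $\mu$ on $S$ with $\mu^G\ll P$. It is the case that $\mu^G$ is the only absolutely continuous invariant probability, and $U\cong1\oplus\lambda^\infty$.
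\item[(ii)] There is no absolutely continuous invariant probability, and $U\cong\lambda^\infty$.
\end{enumerate}
\end{thm}

In case (i), Kakutani's theorem shows that $\mu^G\sim P$ if and only if $\mu\sim P_e$. On two symbols this can fail only when $\mu$ is a point mass, and then $P$ has an atom. This gives the following.

\begin{cor}\label{cor:Z}
A non-atomic non-singular Bernoulli shift on $\{0,1\}^{\bbZ}$ either has an equivalent stationary product probability or has countable Lebesgue spectrum on all of $L^2(P)$.
\end{cor}

\begin{rem*}
The dichotomy of \cite{Ko1} follows by the Riemann--Lebesgue lemma. Atoms do have to be excluded. If $P_k(\{0\})=2^{-|k|-1}$, the constant sequence $1$ is an invariant atom, so the shift is not of zero type. The other atoms lie on infinite orbits, so there is no equivalent invariant probability.
\end{rem*}

The two cases of Theorem \ref{thm:main} are distinguished by the condition
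\begin{equation}\label{eq:star}
\sum_{h\in G}\|\xi_h-\omega\|^2<\infty\quad\text{for some }\omega\in\cH.
\end{equation}
If \eqref{eq:star} holds, Lemma \ref{lem:limit} gives (i). If it fails, Lemmas \ref{lem:upper} and \ref{lem:lower} give $U\cong\lambda^\infty$. This representation has no non-zero invariant vector, so (ii) holds. We begin with the estimate behind the last two lemmas.

\subsection{A Poincar\'e inequality}

\begin{prop}\label{prop:poincare}
Let $z$ be a function from $G$ to a separable Hilbert space with $d_z(g)<\infty$ for all $g$. Let $B\subset G$ be finite and non-empty, and let $\bar z$ be the mean of $z$ over $B$. Then
\[
\sum_{g\in B}\|z(g)-\bar z\|^2\le\frac{2}{|B|}\sum_{g\in B}d_z(g).
\]
\end{prop}

\begin{proof}
Both sides are additive over the coordinates in an orthonormal basis, so we may assume that $z\in\mathcal D(G)$. Since $z(g)-z(e)=(\lambda_g^{-1}z-z)(e)$, both sides depend continuously on the finitely many vectors $\lambda_g^{-1}z-z\in\ell^2(G)$, $g\in B$. By Theorem \ref{ext:PT}(a) we may therefore assume that $z\in\ell^2(G)$.

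Let $n=|B|$. The left side is the supremum of $|\ip{z}{t}|^2$ over the unit vectors $t\in\ell^2(B)$ with $\sum_gt(g)=0$. Fix such a $t$ and put
\[
A=\sum_{g\in B}t(g)\lambda_g,\qquad M=\frac1n\sum_{g\in B}\lambda_g,\qquad\Delta=1-MM^*.
\]
Then $0\le\Delta\le1$. The vectors $\bar t$ and $n^{-1/2}1_B$ are orthonormal in $\ell^2(B)$. Bessel's inequality gives, for $v\in\ell^2(G)$,
\[
\|A^*v\|^2+n\|M^*v\|^2\le\sum_{g\in B}\|\lambda_g^{-1}v\|^2=n\|v\|^2 .
\]
In other words $AA^*\le n\Delta$.

Let $\tau(\cdot)=\ip{\cdot\,\delta_e}{\delta_e}$ be the trace on the von Neumann algebra generated by $\lambda$. Note that $t=A\delta_e$, that $\tau(A^*A)=1$ and that $\tau(MM^*)=1/n$. For $\epsilon>0$ let $W=(1-\Delta)(\Delta+\epsilon)^{-1}\ge0$. Then $(\Delta+\epsilon)^{-1}\le1+W$ and $W\Delta\le1-\Delta$, so
\begin{align*}
\ip{(\Delta+\epsilon)^{-1}t}{t}&\le\tau(A^*A)+\tau(A^*WA)=1+\tau(W^{1/2}AA^*W^{1/2})\\
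&\le1+n\,\tau(W\Delta)\le1+n\,\tau(MM^*)=2 .
\end{align*}
By Cauchy--Schwarz, $|\ip zt|^2\le2\ip{(\Delta+\epsilon)z}{z}$. Let $\epsilon\to0$. Since $M^*z$ is the mean of the vectors $\lambda_g^{-1}z$, $g\in B$, we have
\[
\ip{\Delta z}{z}=\frac1n\sum_{g\in B}\|\lambda_g^{-1}z-M^*z\|^2\le\frac1n\sum_{g\in B}\|\lambda_g^{-1}z-z\|^2=\frac1n\sum_{g\in B}d_z(g).\qedhere
\]
\end{proof}

We shall use the proposition together with the following observation. Suppose that $c_g\ge0$ and $\sum_{d(g)\le R}c_g\le C(R+1)$ for all $R\ge0$. Splitting according to the integer part of $d(g)$ gives, for integers $N\ge0$,
\begin{equation}\label{eq:shell}
\sum_{d(g)\ge N}e^{-d(g)/2}c_g\le C\sum_{n\ge N}(n+2)e^{-n/2}<\infty .
\end{equation}
For $a,b\in G$ define
\[
\mathcal E(a,b)=\sum_{g\in G}e^{-d(g)/2}\,\|\xi_{ga}-\xi_{gb}\|^2 .
\]

\begin{lem}\label{lem:energy}
We have $\mathcal E(a,b)<\infty$ for all $a,b\in G$. If \eqref{eq:star} fails, then $d(g)\to\infty$ as $g\to\infty$, and $\mathcal E(a,sa)\to0$ as $a\to\infty$ for each fixed $s\in G$.
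\end{lem}

\begin{proof}
Fix $a,s\in G$ and let $z(h)=\xi_{ha}$, so that $d_z=d$. Let $F$ be a finite subset of $\{d\le R\}$ and let $B=F\cup Fs$. On $B$ we have $d\le2R+2d(s)$, so Proposition \ref{prop:poincare} gives
\[
\sum_{g\in F}\|z(gs)-z(g)\|^2\le4\sum_{h\in B}\|z(h)-\bar z\|^2\le16\,(R+d(s)).
\]
Therefore
\begin{equation}\label{eq:right}
\sum_{d(g)\le R}\|\xi_{gsa}-\xi_{ga}\|^2\le16\,(R+d(s)),
\end{equation}
and $\mathcal E(a,sa)<\infty$ by \eqref{eq:shell}.

Suppose that $d(g_n)\le R$ for distinct $g_1,g_2,\dots$. After passing to a subsequence, $\xi_{g_n}$ converges weakly to some $\omega$. By \eqref{eq:right} with $a=e$, the sequence $\xi_{g_ns}$ converges weakly to $\omega$ for every $s$. Lower semicontinuity of the norm and Fatou's lemma give $\sum_s\|\omega-\xi_s\|^2\le\liminf d(g_n)\le R$, which is \eqref{eq:star}.

Thus if \eqref{eq:star} fails, the sets $\{d<N\}$ are finite. By \eqref{eq:shell} and \eqref{eq:right}, the part of $\mathcal E(a,sa)$ with $d(g)\ge N$ is small for large $N$, uniformly in $a$. Each of the remaining finitely many terms tends to $0$ as $a\to\infty$, because $\sum_a\|\xi_{gsa}-\xi_{ga}\|^2=d(gsg^{-1})<\infty$.
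\end{proof}

\begin{rem*}
For abelian $G$ the sum in \eqref{eq:right} is at most $d(s)$, even when taken over all $g$. So for $G=\bbZ$ neither Proposition \ref{prop:poincare} nor Theorem \ref{ext:PT} is needed.
\end{rem*}

\subsection{The Koopman representation}

The first lemma is the classical computation for a stationary Bernoulli action.

\begin{lem}\label{lem:limit}
If \eqref{eq:star} holds, then so does (i).
\end{lem}

\begin{proof}
The vector $\omega$ is the limit of $\xi_h$, so it is a non-negative unit vector. Let $\mu=\omega^2\nu$. Choose an orthonormal basis $\omega_0=\omega,\omega_1,\dots$ of $\cH$. The vectors $[(\omega_{\alpha(h)})_h]$, with $\alpha$ a finitely supported function from $G$ to the index set, are orthonormal. They form a basis: for local $\eta$, the vector $[\eta]$ is the limit as $F\uparrow G$ of the vectors obtained by replacing $\eta_h$ with $\omega$ for $h\notin F$.

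The group permutes this basis. The vector with $\alpha=0$ is fixed and equals $\sqrt{d\mu^G/dP}$. All the other basis vectors have finite stabilisers, so the orthogonal complement of the fixed vector embeds in $\lambda^\infty$. In particular the invariant vector is unique up to scalars, and so is the absolutely continuous invariant probability.

It remains to find infinitely many free orbits. Let $F\subset G$ be finite with $|F|\ge2$ and take $h\notin FF^{-1}F$. Suppose that $g\ne e$ stabilises $F\cup\{h\}$. Then $gh\in F$, and $gf\in F$ for some $f\in F$. This forces $h\in FF^{-1}F$, a contradiction. So $\alpha=1_{F\cup\{h\}}$ has a free orbit, and different values of $|F|$ give different orbits.
\end{proof}

We will use twice that if $\theta\in\cH\otimes\cH$ is antisymmetric and $p,q$ are unit vectors, then
\begin{equation}\label{eq:anti}
|\ip{p\otimes q}{\theta}|=|\ip{p\otimes(q-p)}{\theta}|\le\|\theta\|\,\|p-q\| .
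\end{equation}

\begin{lem}\label{lem:upper}
If \eqref{eq:star} fails, then $U$ embeds in $\lambda^\infty$.
\end{lem}

\begin{proof}
We first show that the vectors
\[
w=(1-V_{ab})[\zeta],\qquad a\ne b,\quad\zeta\text{ local},
\]
span a dense subspace. Otherwise some unit vector $f$ is fixed by every $V_{ab}$. The probability $m=|f|^2P$ is then exchangeable. Its tail $\sigma$-algebra is trivial because $m\ll P$. By de Finetti's theorem \cite{HS}, $m=\mu^G$ for some $\mu\ll\nu$. Let $\omega=\sqrt{d\mu/d\nu}$. The Hellinger integral does not decrease on passing to marginals, so for all finite $F\subset G$,
\[
0<\rho(m,P)\le\prod_{h\in F}\ip{\omega}{\xi_h}\le\exp\Big(-\frac12\sum_{h\in F}\|\xi_h-\omega\|^2\Big).
\]
This gives \eqref{eq:star}, contrary to the assumption.

Fix $w=(1-V_{ab})[\zeta]$ and a local family $\eta$. Let $F\supset\{a,b\}$ be a finite set outside which $\eta$ and $\zeta$ agree with $\xi$. For all but finitely many $g$ we have $a,b\notin gF$, and then
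\[
\ip{U_g[\eta]}{w}=\ip{\xi_{g^{-1}a}\otimes\xi_{g^{-1}b}}{\zeta_a\otimes\zeta_b-\zeta_b\otimes\zeta_a}\prod_{h\ne a,b}\ip{\eta_{g^{-1}h}}{\zeta_h}.
\]
Apply \eqref{eq:anti} to the first factor and \eqref{eq:hell} to the product over $h\notin F\cup gF$. We get
\[
|\ip{U_g[\eta]}{w}|\le2e^{2|F|}\,e^{-d(g)/2}\,\|\xi_{g^{-1}a}-\xi_{g^{-1}b}\| .
\]
By Lemma \ref{lem:energy}, the right side is square summable in $g$.

Now we use the standard argument for square integrable coefficients. Let $C_wv=(\ip{v}{U_gw})_{g\in G}$, defined for all $v$ for which this belongs to $\ell^2(G)$. The operator $C_w$ is closed and intertwines $U$ with $\lambda$. By the last estimate it is densely defined. Its polar decomposition gives a partial isometry $J_w$ intertwining $U$ with $\lambda$, and $\ker J_w=\ker C_w\subset w^\perp$.

Choose a sequence $w_1,w_2,\dots$ of these vectors with dense span. Then $v\mapsto(2^{-j}J_{w_j}v)_{j\ge1}$ is a bounded injective intertwiner of $U$ with $\lambda^\infty$. Its polar part is the required embedding.
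\end{proof}

\begin{lem}\label{lem:lower}
If \eqref{eq:star} fails, then $\lambda^\infty$ embeds in $U$.
\end{lem}

\begin{proof}
Let $\epsilon_j=2^{-j}/(10e^4)$ for $j\ge1$. By Lemma \ref{lem:energy} we can choose inductively first $s_j$ and then $a_j$ so that, with $b_j=s_ja_j$,
\begin{enumerate}
\item $e^{-d(s_j)/2}\le\epsilon_j$, and in particular $s_j\ne e$;
\item $\mathcal E(a_j,b_j)\le\epsilon_j^2$;
\item $e^{-d(g)/2}\le\epsilon_j$ for all $i<j$ and all $g\in O_{ij}:=\{a_j,b_j\}\{a_i,b_i\}^{-1}$.
\end{enumerate}
Fix an orthonormal pair $p,q\in\cH$. Let $\zeta^j$ be equal to $p$ at $a_j$, to $q$ at $b_j$ and to $\xi$ elsewhere, and put $w_j=2^{-1/2}(1-V_{a_jb_j})[\zeta^j]$. This unit vector is the tensor product of an antisymmetric unit vector at the coordinates $a_j,b_j$ with the vectors $\xi_h$ at the other coordinates.

Let $i\le j$. If $g\notin O_{ij}$, the pairs $\{ga_i,gb_i\}$ and $\{a_j,b_j\}$ are disjoint. Then \eqref{eq:anti} and \eqref{eq:hell} give
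\[
|\ip{U_gw_i}{w_j}|\le e^4e^{-d(g)/2}\,\|\xi_{ga_i}-\xi_{gb_i}\|\,\|\xi_{g^{-1}a_j}-\xi_{g^{-1}b_j}\| .
\]
By Cauchy--Schwarz and (2), these terms sum to at most $e^4\epsilon_i\epsilon_j$. For the at most four elements $g\in O_{ij}$ we use $|\ip{U_gw_i}{w_j}|\le e^4e^{-d(g)/2}$, which also follows from \eqref{eq:hell}. Since $O_{jj}=\{e,s_j,s_j^{-1}\}$, conditions (1) and (3) bound this by $e^4\epsilon_j$, except when $i=j$ and $g=e$. By symmetry, for all $i$ and $j$,
\[
\sum_{g\in G}\big|\ip{U_gw_i}{w_j}-\delta_{ij}\delta_{g,e}\big|\le5e^4\epsilon_{\max(i,j)}=2^{-\max(i,j)-1}.
\]
The sum of the right side over $j$ is $(i+1)2^{-i-1}\le\frac12$. By Schur's test, the Gram matrix of the family $(U_gw_j)_{g\in G,\,j\ge1}$ is within $\frac12$ of the identity in operator norm. So $\delta_g\otimes\delta_j\mapsto U_gw_j$ extends to a bounded injective intertwiner of $\lambda^\infty$ with $U$. Its polar part is the required embedding.
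\end{proof}

This completes the proof of Theorem \ref{thm:main}.

\section{Conservative Bernoulli actions are weakly mixing}

In this section $G$ is amenable, $S=\{0,1\}$ and $P$ is non-atomic. We take $\nu$ to be the counting measure, so that $\xi_h(i)=\sqrt{P_h(i)}>0$.

\begin{thm}\label{thm:wm}
Every non-atomic non-singular Bernoulli action of a countably infinite amenable group on $\{0,1\}^G$ is either dissipative or weakly mixing.
\end{thm}

Together with Theorem \ref{thm:main}, this shows that such an action, if it is neither dissipative nor equivalent to a stationary one, is weakly mixing with $U\cong\lambda^\infty$.

The plan of the proof is that of \cite{Ko2,Da,BKV}: we show that invariant functions are exchangeable and apply the following theorem of Aldous and Pitman \cite{AP}, as stated in \cite[Section 2.3]{BKV}. The new step is Lemma \ref{lem:bad}.

\begin{extthm}\label{ext:AP}
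If $P$ is a non-atomic product measure on $\{0,1\}^G$ with $0<P_h(0)<1$ for all $h$, then a set which is invariant under all the maps $\sigma_{ab}$ has measure $0$ or $1$.
\end{extthm}

Fix $a\ne b$ and write
\[
\sigma=\sigma_{ab},\qquad A=\{x:x_a\ne x_b\},\qquad u_g(x)=1_A(T_gx)\,T_g'(x).
\]
The map $\sigma$ preserves $A$ and is the identity outside $A$. We recall a form of Hopf's criterion, with its short proof.

\begin{lem}\label{lem:hopf}
For almost every $x\in A$, we have $x\in\fC$ if and only if $\sum_gu_g(x)=\infty$.
\end{lem}

\begin{proof}
One direction holds because $u_g\le T_g'$. For the other, let $E=\{x\in A:\sum_gu_g(x)\le M\}$ and $N(x)=\#\{g:T_gx\in E\}$. The function $N$ is invariant, and $\int_AN\,dP=\int_E\sum_gu_g\,dP\le M$. So the sets $E_n=E\cap\{N\le n\}$ exhaust $E$. Since $\int_{E_n}\sum_gT_g'\,dP=\sum_gP(T_gE_n)\le n$, the set $E\cap\fC$ is null.
\end{proof}

For $\epsilon>0$ and $i\in\{0,1\}$ let
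\[
W_\epsilon^i=\big\{g\in G:|\log\xi_{ga}(i)-\log\xi_{gb}(i)|>\epsilon\big\},\qquad W_\epsilon=W_\epsilon^0\cup W_\epsilon^1.
\]

\begin{lem}\label{lem:bad}
For almost every $x\in A$ we have $\sum_{g\in W_\epsilon}u_g(x)<\infty$.
\end{lem}

\begin{proof}
Fix $i$, and put $z(h)=\xi_h(i)$ and $\kappa(g)=z(ga)+z(gb)$. For all but finitely many $g$, the coordinates $a,b,g^{-1}a,g^{-1}b$ are distinct. On $A\cap T_g^{-1}A$ the symbol $i$ occurs at one of $a,b$ and at one of $g^{-1}a,g^{-1}b$. Integrating the product formula for $\sqrt{T_g'}$ and using \eqref{eq:hell} for the other coordinates, we get
\begin{equation}\label{eq:sqrtu}
\int_A\sqrt{u_g}\,dP\le e^4e^{-d(g)/2}\,\kappa(g)\,\kappa(g^{-1}).
\end{equation}

Let $F$ be a finite subset of $W_\epsilon^i\cap\{d\le R\}$. Let $\bar z$ be the mean of $z$ over $B=(F\cup F^{-1})\{a,b\}$, and put $\delta(g)=|z(ga)-\bar z|+|z(gb)-\bar z|$. With $D=\max(d(a),d(b))$ we have $d_z\le d\le2R+2D$ on $B$. By Proposition \ref{prop:poincare}, each of the sums $\sum_{g\in F}\delta(g)^2$ and $\sum_{g\in F}\delta(g^{-1})^2$ is at most $16(R+D)$.

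For $g\in F$ we have
\[
\delta(g)\ge|z(ga)-z(gb)|\ge\kappa(g)/c,\qquad\text{where }c=2/(1-e^{-\epsilon}).
\]
Also $|\kappa(h)-2\bar z|\le\delta(h)$ for all $h$, so $\kappa(g^{-1})\le\kappa(g)+\delta(g)+\delta(g^{-1})$. Hence
\[
\sum_{g\in F}\kappa(g)\kappa(g^{-1})\le\sum_{g\in F}c\,\delta(g)\big((c+1)\delta(g)+\delta(g^{-1})\big)\le16c(c+2)(R+D).
\]
By \eqref{eq:shell} and \eqref{eq:sqrtu}, the function $\sum_{g\in W_\epsilon^i}\sqrt{u_g}$ is integrable on $A$. It is therefore finite almost everywhere on $A$, and then so is $\sum_{g\in W_\epsilon^i}u_g$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:wm}]
By the product formula,
\[
T_g'(\sigma x)=\gamma(x)\,\frac{P_{ga}(x_b)P_{gb}(x_a)}{P_{ga}(x_a)P_{gb}(x_b)}\,T_g'(x),
\]
where $\gamma(x)>0$ does not depend on $g$. The points $T_g\sigma x$ and $T_gx$ differ only at the coordinates $ga$ and $gb$. So for all but finitely many $g\notin W_\epsilon$,
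\begin{equation}\label{eq:compare}
e^{-4\epsilon}u_g(x)\le u_g(\sigma x)/\gamma(x)\le e^{4\epsilon}u_g(x).
\end{equation}
By Lemmas \ref{lem:hopf} and \ref{lem:bad}, the set $\fC$ is $\sigma$-invariant. Since $a,b$ were arbitrary, Theorem \ref{ext:AP} shows that the action is dissipative or conservative.

Suppose that it is conservative. Let $G$ act ergodically on a probability space $(Y,Q)$, preserving $Q$, and diagonally on $\bbX\times Y$. We write $v=(x,y)$ and $\sigma v=(\sigma x,y)$. For a finite $\Psi\subset G$ and a bounded function $f$ put
\[
M_\Psi f(v)=\frac{\sum_{g\in\Psi}u_g(x)f(gv)}{\sum_{g\in\Psi}u_g(x)},
\]
with the value $0$ if the denominator vanishes. Let $(\Phi_n)$ be a left F\o lner sequence, and define on $A\times Y$
\[
K_nf=\frac1{|\Phi_n|}\sum_{k\in\Phi_n}M_{\Phi_nk^{-1}}f .
\]
The denominators here are at least $u_e=1$. So $K_n$ is positive and fixes the bounded invariant functions. The chain rule gives $M_{\Phi_nk^{-1}}f(v)=M_{\Phi_n}f(k^{-1}v)$. Changing variables, we find
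\[
\int_{A\times Y}K_nf=\frac1{|\Phi_n|}\int\sum_{k\in\Phi_n}u_k\,M_{\Phi_n}f=\frac1{|\Phi_n|}\sum_{g\in\Phi_n}\int u_g(x)f(gv)=\int_{A\times Y}f,
\]
all integrals being with respect to $P\times Q$. Thus $K_n$ is a contraction of $L^1(A\times Y)$.

Let $f$ be bounded and depend only on $y$ and on finitely many coordinates of $x$. We claim that
\begin{equation}\label{eq:claim}
K_nf(v)-K_nf(\sigma v)\to0\quad\text{for a.e. }v\in A\times Y.
\end{equation}
Let $E$ be the union of $W_\epsilon$ with a finite set, chosen so that \eqref{eq:compare} holds and $f(g\sigma v)=f(gv)$ for $g\notin E$. By Lemma \ref{lem:bad}, the sum $C(x)=\sum_{g\in E}\big(u_g(x)+u_g(\sigma x)/\gamma(x)\big)$ is finite for almost every $x\in A$. For finite $\Psi\ni e$, comparing the two weighted averages gives
\[
|M_\Psi f(v)-M_\Psi f(\sigma v)|\le\|f\|_\infty\Big(2(e^{4\epsilon}-1)+\frac{4C(x)}{\sum_{g\in\Psi}u_g(x)}\Big).
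\]
For any finite $L\subset G$, the proportion of $k\in\Phi_n$ with $L\subset\Phi_nk^{-1}$ tends to $1$. By Lemma \ref{lem:hopf}, $\sum_{g\in L}u_g(x)$ can be made arbitrarily large. So the upper limit of the absolute value in \eqref{eq:claim} is at most $2\|f\|_\infty(e^{4\epsilon}-1)$. Letting $\epsilon\to0$ proves the claim.

Now let $\varphi\in L^\infty(\bbX\times Y)$ be invariant. On $A\times Y$ we have $\varphi=K_nf+K_n(\varphi-f)$. By \eqref{eq:claim} and bounded convergence,
\[
\|\varphi-\varphi\circ\sigma\|_{L^1(A\times Y)}\le\big(1+\|dP\circ\sigma/dP\|_\infty\big)\,\|\varphi-f\|_{L^1(A\times Y)}.
\]
The derivative is bounded and the functions $f$ are dense in $L^1$, so $\varphi\circ\sigma=\varphi$. This holds for all $a,b$. By Theorem \ref{ext:AP}, $\varphi$ depends only on $y$, and by ergodicity of $Y$ it is constant.
\end{proof}

\section{A Bernoulli action without Lebesgue spectrum}

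In this section $\betti(G)>0$. We construct a product measure on $\{0,1\}^G$ for which both alternatives of Theorem \ref{thm:main} fail. The construction, which truncates a cocycle and multiplies it by a small constant, follows the one used by Vaes and Wahl \cite[Section 5]{VW} to obtain non-amenable actions.

\subsection{Construction of the product measure}

The group is not amenable, so by Kesten's criterion there is a finite $F\subset G$ with
\begin{equation}\label{eq:kesten}
\Big\|\sum_{g\in F}\lambda_g\Big\|<|F| .
\end{equation}
Consequently $\|y\|\le C\sum_{g\in F}\|\lambda_gy-y\|$ for some $C$ and all $y\in\ell^2(G)$.

Take $z$ as in Theorem \ref{ext:PT}(b). Passing to its real or imaginary part, we may assume that it is real. Let $z_n=\max(-n,\min(z,n))$. Then $d_{z_n}\le d_z$, and $\lambda_gz_n-z_n\to\lambda_gz-z$ in $\ell^2(G)$ by dominated convergence. Suppose that every $z_n$ were of the form $y_n+\text{const}$ with $y_n\in\ell^2(G)$. The sequence $(y_n)$ would then be Cauchy, and $d_z$ would be bounded. So some $d_{z_n}$ is unbounded. Replacing $z$ by $z_n/n$, we may assume that $|z|\le1$.

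For $0<t\le\pi/12$ define $P^t=\prod_hP_h^t$ by
\[
P_h^t(0)=\cos^2\Big(\frac\pi4+tz(h)\Big)\in\Big[\frac14,\frac34\Big].
\]

\begin{thm}\label{thm:converse}
For small $t>0$, the measure $P^t$ is non-singular, it has no absolutely continuous invariant probability, and its Koopman representation is not weakly contained in $\lambda$. If $G$ has an infinite amenable subgroup, $z$ can be chosen so that in addition the action is not of zero type.
\end{thm}

\begin{proof}
Write $P=P^t$. The vectors $\xi_h$ lie on the unit circle at the angles $\pi/4+tz(h)$. Hence $(2t/\pi)^2d_z\le d\le t^2d_z$, and $P$ is non-singular. Since $\cos r\ge e^{-r^2}$ for $|r|\le1$, we also have
\begin{equation}\label{eq:lowerrho}
\ip{U_g1}{1}=\prod_{h\in G}\cos\big(t\,(z(gh)-z(h))\big)\ge e^{-t^2d_z(g)} .
\end{equation}

Suppose that $m\ll P$ is an invariant probability. Choose $M$ so that $E=\{dm/dP\le M\}$ has $m(E)\ge3/4$. On $E\cap T_g^{-1}E$ both $P$ and $P\circ T_g$ dominate $m/M$. Hence $\rho(P,P\circ T_g)\ge1/(2M)$ for all $g$. By \eqref{eq:hell}, $d$ is bounded, and so is $d_z$. This is a contradiction.

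By \eqref{eq:kesten} and \eqref{eq:lowerrho}, for small $t$ we have $\|\sum_{g\in F}U_g\|>\|\sum_{g\in F}\lambda_g\|$. So $U$ is not weakly contained in $\lambda$. Finally, if $G$ has an infinite amenable subgroup, we can take $d_z$ bounded on an infinite set. By \eqref{eq:lowerrho}, $\ip{U_g1}{1}$ stays away from $0$ on that set.
\end{proof}

Theorems \ref{thm:main} and \ref{thm:converse} combine as follows.

\begin{cor}\label{cor:char}
For a countably infinite group $G$ the following are equivalent.
\begin{enumerate}
\item[(a)] $\betti(G)=0$.
\item[(b)] Every non-singular Bernoulli action of $G$ with no absolutely continuous invariant probability has Koopman representation $\lambda^\infty$.
\end{enumerate}
If $G$ has an infinite amenable subgroup, for instance an element of infinite order, they are also equivalent to:
\begin{enumerate}
\item[(c)] Every non-singular Bernoulli action of $G$ with no absolutely continuous invariant probability is of zero type.
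\end{enumerate}
\end{cor}

\begin{rem*}
The implications (a)$\Leftrightarrow$(b)$\Rightarrow$(c) hold for all countably infinite groups. We do not know whether the weaker property (c) implies (a) for torsion groups with no infinite amenable subgroup.
\end{rem*}

\begin{thebibliography}{BKV}

\bibitem[AP]{AP} D. Aldous and J. Pitman, \emph{On the zero-one law for exchangeable events}, Ann. Probab. 7 (1979), 704--723.

\bibitem[AK]{AK} N. Avraham-Re'em and Z. Kosloff, \emph{Asymmetry of $\ell^2$-cohomology via skewed F\o lner geometry}, arXiv:2605.12360.

\bibitem[BV1]{BV1} T. Berendschot and S. Vaes, \emph{Nonsingular Bernoulli actions of arbitrary Krieger type}, Anal. PDE 15 (2022); arXiv:2005.06309.

\bibitem[BV2]{BV2} T. Berendschot and S. Vaes, \emph{Bernoulli actions of type ${\rm III}_0$ with prescribed associated flow}, arXiv:2106.02471.

\bibitem[BKV]{BKV} M. Bj\"orklund, Z. Kosloff and S. Vaes, \emph{Ergodicity and type of nonsingular Bernoulli actions}, Invent. Math. 224 (2021), 573--625.

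\bibitem[CG]{CG} J. Cheeger and M. Gromov, \emph{$L_2$-cohomology and group cohomology}, Topology 25 (1986), 189--215.

\bibitem[Da]{Da} A. I. Danilenko, \emph{Weak mixing for nonsingular Bernoulli actions of countable amenable groups}, Proc. Amer. Math. Soc. 147 (2019); arXiv:1807.05905.

\bibitem[HS]{HS} E. Hewitt and L. J. Savage, \emph{Symmetric measures on Cartesian products}, Trans. Amer. Math. Soc. 80 (1955), 470--501.

\bibitem[Kak]{Kak} S. Kakutani, \emph{On equivalence of infinite product measures}, Ann. of Math. 49 (1948), 214--224.

\bibitem[Ko1]{Ko1} Z. Kosloff, \emph{The zero-type property and mixing of Bernoulli shifts}, Ergodic Theory Dynam. Systems 33 (2013); arXiv:1001.4261.

\bibitem[Ko2]{Ko2} Z. Kosloff, \emph{Proving ergodicity via divergence of time averages}, Studia Math. 248 (2019).

\bibitem[PT]{PT} J. Peterson and A. Thom, \emph{Group cocycles and the ring of affiliated operators}, Invent. Math. 185 (2011), 561--592.

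\bibitem[VW]{VW} S. Vaes and J. Wahl, \emph{Bernoulli actions of type ${\rm III}_1$ and $L^2$-cohomology}, Geom. Funct. Anal. 28 (2018), 518--562.

\end{thebibliography}

\end{document}
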